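\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\bag}{\mathsf{bag}}
\newcommand{\cone}{\mathsf{cone}}
\newcommand{\type}{\mathsf{type}}
\newcommand{\cl}{\mathsf{cl}}
\newcommand{\rep}{\mathsf{rep}}
\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\cL}{\mathcal{L}}

\title{Approximating Maximum Disjoint Paths\\ in Fixed-Parameter Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
In \textsc{Maximum Disjoint Paths}, we are given an undirected graph and a set of vertex pairs, and we have to join as many of the pairs as possible by vertex-disjoint paths. Deciding whether $k$ pairs can be joined is W[1]-hard when parameterized by $k$. We prove that the problem has a fixed-parameter approximation algorithm with polynomial loss. For every fixed $\varepsilon>0$, in time $f(k)\cdot n^{O(1)}$ we can either join $k$ pairs or conclude that at most $O(k^{5+\varepsilon})$ pairs can be joined. Neither the graph nor the set of pairs is restricted. This settles the approximability of the case that remained open in the classification of demand patterns by Marx and Wollan (SODA 2015).
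\end{abstract}

\section{Introduction}

The \textsc{Disjoint Paths} problem asks whether $k$ given pairs of vertices of a graph can be joined by pairwise vertex-disjoint paths. Robertson and Seymour~\cite{RS95} solved it in time $f(k)\cdot n^3$, and the dependence on the size of the graph has since been made almost linear~\cite{KPS24}. In the optimization version, choosing the pairs is part of the task. An instance of \textsc{Maximum Disjoint Paths} consists of an undirected graph $G$ and a set $M$ of pairs of distinct vertices, called \emph{demands}. A path is \emph{valid} if its ends form a demand, and $\nu(G,M)$ is the maximum number of pairwise vertex-disjoint valid paths in $G$.

This is one of the basic problems in the study of approximation algorithms. A greedy algorithm achieves the ratio $O(\sqrt n)$~\cite{KS04}. Under a standard complexity assumption, no polynomial-time algorithm achieves the ratio $2^{O(\log^{1-\varepsilon}n)}$, even on grids~\cite{CKN21}. Much better ratios are known if a vertex may be shared by a constant number of paths~\cite{CE13}, or if the treewidth is small~\cite{EMPR16}. These results do not help in finding a small number $k$ of disjoint valid paths in a large general graph. For this one can try all sets of $k$ demands, which takes time $n^{O(k)}$.

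Marx and Wollan~\cite{MW15} studied when this search can be avoided. They view $M$ as the edge set of a \emph{demand graph} taken from a hereditary class, and they prove a trichotomy for the parameter $k$.
\begin{enumerate}
\item If the class excludes some matching and some skew biclique (half graph), then the problem is fixed-parameter tractable.
\item If it excludes some matching but contains all skew bicliques, then the problem is W[1]-hard, but it has an \emph{fpt approximation}. This is an algorithm running in time $f(k)\cdot n^{O(1)}$ that finds $k$ disjoint valid paths or concludes that $\nu(G,M)<g(k)$, for some function $g$.
\item If it contains all matchings, then the problem is W[1]-hard, and valid paths do not have the Erd\H{o}s--P\'osa property.
\end{enumerate}
The third case is the unrestricted problem, because every demand can be moved to two new pendant vertices. The classification leaves open whether this case has an fpt approximation. To the best of our knowledge, none was known for any function $g$.

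The algorithm for the second case certifies that $\nu(G,M)$ is small by producing a small set of vertices that meets all valid paths. In the third case such a set need not exist. For example, place the demands on the boundary of a large grid so that they cross pairwise. Then $\nu(G,M)=1$, but many vertices are needed to meet all valid paths.

\paragraph{Our results}
We show that the unrestricted problem has an fpt approximation, and that $g$ can be taken to be a polynomial.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there are a constant $c$, a computable function $f$, and a deterministic algorithm with the following specification. Given an $n$-vertex graph $G$, a set $M$ of demands, and an integer $k\ge1$, it runs in time $f(k)\cdot n^{c}$ and either returns $k$ pairwise vertex-disjoint valid paths, or correctly reports that $\nu(G,M)<c\cdot k^{5+\varepsilon}$.
\end{theorem}

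The function $f$ comes from graph minor theory and is very large, and $c$ depends on $\varepsilon$. The theorem has the following consequences.

\begin{corollary}\label{cor:main}
Let $\nu=\nu(G,M)$ and fix $\varepsilon>0$.
\begin{enumerate}
\item One can find $\Omega(\nu^{1/(5+\varepsilon)})$ disjoint valid paths in time $f'(\nu)\cdot n^{O(1)}$, for a computable $f'$.
\item One can find $\rho(\nu)$ disjoint valid paths in polynomial time, for a function $\rho$ tending to infinity.
\end{enumerate}
Both statements and Theorem~\ref{thm:main} also hold for \textsc{Maximum Edge-Disjoint Paths}.
\end{corollary}

\paragraph{Our techniques}
We follow the scheme that Schirrmacher, Siebertz, Stamoulis, Thilikos, and Vigny~\cite{SSSTV24} used for model checking first-order logic with disjoint-paths predicates. They decompose the graph into unbreakable parts, and they summarize whatever is attached to a part by boundedly many representatives. In a part with a large clique minor, the generic folio lemma of Robertson and Seymour makes the existence of disjoint paths a local matter. The other parts are handled with irrelevant vertices, following~\cite{GST23}. The scheme itself goes back to the topological minor test of Grohe, Kawarabayashi, Marx, and Wollan~\cite{GKMW11}.

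The theorem of~\cite{SSSTV24} does not apply to our problem, since the demands form a binary relation that has nothing to do with the edges of the graph. Indeed, the hardness result above makes an exact algorithm unlikely. We adapt the scheme in three steps.

First, we find a bag of an unbreakable decomposition that meets many paths of an optimal solution. We replace the terminals outside this bag by representatives, after which the set of terminals is unbreakable. This loses a factor of $O(k^3)$.

Second, we reduce the treewidth. Given a large clique minor or a large flat wall, we either route $k$ demands or delete a vertex at no loss. The usual irrelevant vertex rule does not suffice here, because every region of the wall may contain terminals. We show that if these terminals have many different partners, then $k$ demands can be routed. If they have few partners, then their demands can be encoded by a few additional apex vertices.

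Third, we treat graphs of bounded treewidth. The width that we reach is far larger than the number of paths that we preserve, so an approximation ratio depending on the width would be useless. We give an algorithm in which only the running time depends on the width. It rests on a statement in the spirit of the Erd\H{o}s--Szekeres theorem: among $O(k^{2+\varepsilon})$ pairs of leaves of a tree, some $k$ are arranged simply enough to be found by dynamic programming.

\paragraph{Organization}
Section~\ref{sec:prelims} states the results that we use. Section~\ref{sec:clique} deals with large clique minors, and Section~\ref{sec:flat} with flat walls. Section~\ref{sec:types} introduces types and gives the algorithm for bounded treewidth. Section~\ref{sec:algo} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:main}, and Section~\ref{sec:conclusion} lists open questions.

\section{Preliminaries}\label{sec:prelims}

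We write $[k]=\{1,\dots,k\}$. \emph{Fpt time} means time $f\cdot n^{O(1)}$, where $f$ is a computable function of the integer parameters of the statement in question. The case $k=1$ of Theorem~\ref{thm:main} is a connectivity test, so we assume $k\ge2$ throughout.

\subsection{Graphs}

\paragraph{Separations and minors}
Graphs are finite, simple, and undirected. A \emph{separation} of $G$ is a pair $(A,B)$ of vertex sets with $A\cup B=V(G)$ and no edge between $A\setminus B$ and $B\setminus A$. Its \emph{order} is $|A\cap B|$. For $A\subseteq V(G)$, let $N(A)$ be the set of vertices outside $A$ that have a neighbor in $A$, and let $\partial A$ be the set of vertices in $A$ that have a neighbor outside $A$. We use the submodular inequality
\[|\partial(A\cup A')|+|\partial(A\cap A')|\le|\partial A|+|\partial A'|.\]
A \emph{model} of a graph $H$ in $G$ consists of pairwise disjoint connected \emph{branch sets} $B_p\subseteq V(G)$, for $p\in V(H)$, such that $B_p$ and $B_{p'}$ are adjacent whenever $pp'\in E(H)$.

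\paragraph{Linkages}
A \emph{linkage} is a subgraph whose components are paths. Paths with one vertex are allowed. Its \emph{pattern} is the family that lists, for each path, the set of its ends.

\begin{observation}\label{obs:replace}
Let $(A,B)$ be a separation of $G$, let $\cL$ be a linkage, and let $\cL_0=\cL\cap G[B]$. Then $\cL_0$ is a linkage, and each of its ends is an end of $\cL$ or lies in $A\cap B$. Replacing $\cL_0$ by another linkage in $G[B]$ with the same pattern gives a linkage with the pattern of $\cL$. If the replacement moves some ends within $B\setminus A$, then the pattern of $\cL$ changes by the same substitution.
\end{observation}
\begin{proof}
The edges of $\cL$ outside $G[B]$ touch $B$ only in vertices of $A\cap B$ that are ends of $\cL_0$. So each path of $\cL_0$ can be replaced by its counterpart.
\end{proof}

\paragraph{Demands}
The ends of the demands are the \emph{terminals}, and $V(M)$ is the set of all terminals. If $xy\in M$, then $y$ is a \emph{partner} of $x$. For a subgraph $G'$ of $G$, the number $\nu(G',M)$ refers to the valid paths that lie in $G'$.

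For $Z\subseteq V(G)$, the graph $G\oplus Z$ is obtained by adding, for each $z\in Z$, a new vertex $z^*$ adjacent to all partners of $z$ in $G$. A $z$--$z^*$ path that contains no other new vertex becomes a valid path when $z^*$ is deleted. Conversely, every valid path starting in $z$ extends to a $z$--$z^*$ path.

\paragraph{Unbreakability}
We use rooted tree decompositions $(T,\bag)$. The set $\cone(t)$ is the union of the bags of $t$ and its descendants. An \emph{adhesion} is the intersection of two adjacent bags. A set $X\subseteq V(G)$ is \emph{$(q,\theta)$-unbreakable} if every separation $(A,B)$ of $G$ of order at most $\theta$ satisfies $|A\cap X|\le q$ or $|B\cap X|\le q$. In this case, two subsets of $X$ with more than $q$ elements each are joined by a path in $G-Z$ whenever $|Z|\le\theta$.

\begin{proposition}[\cite{CKLPPSW21,Kor25}]\label{prop:decomp}
Given $G$ and $\theta$, one can compute in fpt time a tree decomposition of $G$ in which all adhesions have size at most $\theta$ and all bags are $(\theta,\theta)$-unbreakable.
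\end{proposition}

\subsection{Results from graph minor theory}

\begin{proposition}[\cite{RS95}]\label{prop:dp}
Given $G$ and a pattern with $\ell$ members, one can find a linkage with this pattern, or decide that there is none, in time $f(\ell)\cdot n^{O(1)}$.
\end{proposition}

In particular, for a set $M_0$ of boundedly many demands, we can test in fpt time whether $\nu(G,M_0)\ge k$, and we can find the paths. The next statement is the form of the generic folio lemma that is used in~\cite{SSSTV24}.

\begin{proposition}[{\cite[(5.4)]{RS95}}]\label{prop:generic}
Let $Y\subseteq V(G)$, and fix a model of $K_t$ in $G$ with $t\ge\frac32|Y|$. Suppose that $|\partial A|\ge|Y|$ for every set $A\supseteq Y$ that is disjoint from some branch set. Then, for every partition of $Y$, there are pairwise disjoint connected subgraphs of $G$, one containing each part.
\end{proposition}

We need the irrelevant vertex theorem in two forms. For the computability of the bounds see~\cite{KW10}.

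\begin{proposition}[\cite{RS95,RS12}]\label{prop:roots}
There is a computable function $w_1$ with the following property. If $S\subseteq V(G)$, $|S|\le s$, and $G$ has treewidth greater than $w_1(s)$, then there is a vertex $v\notin S$ such that, for every linkage with all ends in $S$, the graph $G-v$ has a linkage with the same pattern.
\end{proposition}

Such a vertex can be found in fpt time, by testing all vertices and all patterns on $S$.

A \emph{wall of height $h$} is a subdivision of the hexagonal grid with $h$ rows of $h$ bricks. Its outer cycle is the \emph{perimeter}, on which it has four \emph{corners}. Let $W$ be a wall with perimeter $C$ in a graph $H$. Its \emph{compass} is the subgraph induced by $C$ and the component of $H-V(C)$ that contains $W-V(C)$. The wall is \emph{flat} in $H$ if the compass does not contain two disjoint paths joining the two pairs of opposite corners.

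\begin{proposition}[Flat Wall Theorem~\cite{RS95,KTW18,SST24}]\label{prop:flat}
There are computable functions $a$ and $w_2$ and an algorithm that, given $G$ and integers $t,h,N$, returns in fpt time one of the following:
\begin{enumerate}
\item[(i)] a tree decomposition of $G$ of width at most $w_2(t,h,N)$;
\item[(ii)] a model of $K_t$ in $G$;
\item[(iii)] a set $A$ of at most $a(t)$ vertices, a model of the $N\times N$ grid in $G-A$, and, for each branch set, a wall of height $h$ that is flat in $G-A$ and whose compass lies in this branch set.
\end{enumerate}
\end{proposition}

The theorem is usually stated with one large flat wall in~(iii). The form above is obtained in the standard way. One takes $N^2$ well-separated subwalls, which are flat and have disjoint compasses, and connects them along the large wall. See~\cite{SST24} for a detailed treatment of the compasses of subwalls.

\begin{proposition}[{\cite[Section~10]{RS95} and \cite{RS12}}]\label{prop:irr}
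There is a computable function $h$ and an algorithm with the following specification. It is given $G$, integers $a$ and $\ell$, a set $A$ of at most $a$ vertices, and a wall of height $h(a,\ell)$ that is flat in $G-A$. In fpt time it returns a vertex $v$ of the compass such that, for every linkage in $G$ with at most $\ell$ paths and no end in the compass, the graph $G-v$ has a linkage with the same pattern.
\end{proposition}

It matters to us that $v$ does not depend on the ends of the linkage. It is a central vertex of a homogeneous subwall, and the choice of this subwall involves only the compass and $A$. This independence is also used in~\cite{FLPSZ20,GST23}.

\section{Unbreakable terminal sets and large clique minors}\label{sec:clique}

Fix a model of $K_t$ in $G$ with $t>4k$. A set $A\subseteq V(G)$ is \emph{small} if $|\partial A|\le2k$ and $A$ is disjoint from some branch set. The branch sets are connected and pairwise adjacent, so every branch set that meets a small set $A$ also meets $\partial A$. Hence a small set meets at most $2k$ branch sets, and the union of two small sets is disjoint from some branch set.

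\begin{lemma}\label{lem:clique}
Let $q\ge1$, and let $M_0$ be a set of $(3k+1)q$ pairwise disjoint demands. If every small set contains at most $q$ vertices of $V(M_0)$, then $\nu(G,M_0)\ge k$.
\end{lemma}

\begin{proof}
For a set $Y$ of at most $2k$ vertices, let $r(Y)$ be the minimum of $|\partial A|$ over all small sets $A\supseteq Y$. As $Y$ itself is small, $r(Y)\le|Y|$. By submodularity, the union of two sets attaining the minimum attains it too. So there is a largest such set $\cl(Y)$, and it has the following property.
\begin{quote}
$(*)$ If $A\supseteq Y$ is disjoint from some branch set, then $|\partial A|\ge r(Y)$, with equality only if $A\subseteq\cl(Y)$.
\end{quote}

Choose $j\le k$ demands of $M_0$ whose set $Y$ of ends satisfies $r(Y)=2j$, with $j$ as large as possible. The choice $j=0$ is always available. If $j=k$, we are done by Proposition~\ref{prop:generic}. So let $j<k$, and put $A_0=\cl(Y)$ and $S=\partial A_0$.

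At least $3kq$ demands $e\in M_0$ have no end in $A_0$. For each of them, $r(Y\cup e)>2j$ by~$(*)$, and $r(Y\cup e)<2j+2$ by the choice of $j$. Thus $A_e:=\cl(Y\cup e)$ satisfies $|\partial A_e|=2j+1$. Since $|\partial(A_e\cap A_0)|\ge2j$, submodularity gives $|\partial(A_e\cup A_0)|\le2j+1$. Hence $A_0\subseteq A_e$ by~$(*)$. Put $D_e=A_e\setminus A_0$. This set contains both ends of $e$.

We claim that any two of the sets $D_e$ are equal or disjoint. If $A_e\neq A_{e'}$, then $(*)$ gives $|\partial(A_e\cup A_{e'})|\ge2j+2$. So $|\partial(A_e\cap A_{e'})|\le2j$, and therefore $A_e\cap A_{e'}\subseteq A_0$, as claimed. Each $D_e$ contains at most $q$ vertices of $V(M_0)$, so there are at least $3k$ distinct sets $D_e$.

For every $s\in S$, fix a neighbor of $s$ outside $A_0$. As $|S|<2k$, at least $k$ of the distinct sets $D_e$ contain none of these neighbors. For such a set we have $S\subseteq\partial A_e$, so $\partial A_e=S\cup\{u\}$ for a single vertex $u$. If a component $D$ of $G[D_e]$ did not contain $u$, we would have $\partial(A_0\cup D)\subseteq S$, contrary to~$(*)$. Hence $G[D_e]$ is connected and contains a valid path. This gives $k$ disjoint valid paths.
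\end{proof}

If the terminals are unbreakable and the lemma does not apply, then the clique minor is cut off from almost all terminals. In that case we can delete a vertex.

\begin{corollary}\label{cor:clique}
Let $V(M)$ be $(q,2k)$-unbreakable in $G$, and let $t>\max\{4k,\,w_1(q+2k)+2k+1\}$. Suppose that we are given a set $M_0\subseteq M$ of $(3k+1)q$ pairwise disjoint demands with $\nu(G,M_0)<k$, an induced subgraph $G'$ of $G$, and a model of $K_t$ in $G'$. Then we can find in fpt time a vertex $v$ of $G'$ with $\nu(G'-v,M)=\nu(G',M)$.
\end{corollary}

\begin{proof}
We regard the model as a model in $G$. By Lemma~\ref{lem:clique}, some small set $A\subseteq V(G)$ contains $q+1$ vertices of $V(M_0)$. We find such a set by one minimum vertex cut computation for each choice of these $q+1$ vertices and of the avoided branch set.

Let $B=(V(G)\setminus A)\cup\partial A$. Then $(A,B)$ is a separation of order at most $2k$, so $|B\cap V(M)|\le q$. Let $H$ be the subgraph of $G'$ induced by its vertices in $B$, and let $S$ consist of the vertices of $H$ in $\partial A\cup V(M)$. Then $|S|\le q+2k$. The graph $H$ contains at least $t-2k$ branch sets, so its treewidth exceeds $w_1(q+2k)$. Take the vertex $v$ that Proposition~\ref{prop:roots} gives for $H$ and $S$. A linkage of valid paths in $G'$ meets $H$ in a linkage with all ends in $S$. By Observation~\ref{obs:replace}, it can be rerouted to avoid $v$.
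\end{proof}

\section{Excluding large clique minors}\label{sec:flat}

We now treat outcome~(iii) of Proposition~\ref{prop:flat}. Throughout this section let
\[r=q+k,\qquad R=2k^2r,\qquad N=2kR.\]
The vertices of a grid are called \emph{cells} and are written as (row, column). The \emph{sites} of the $N\times N$ grid are the $R$ cells $p_i=(2k,2ki)$, for $i\in[R]$.

\subsection{Routing through a grid}

The following routing fact is folklore.

\begin{lemma}\label{lem:wires}
Consider a grid with $2k-1$ rows, and $k$ cells of its middle row in columns $c_1<\dots<c_k$. Suppose that $c_s-c_{s-1}\ge k$ for all $s\in[k]$, where $c_0=0$. Then any $k$ cells of the first column can be joined to these cells by disjoint paths, in any prescribed pairing.
\end{lemma}

\begin{proof}
Let $\ell\le k$. In a grid with at least $k$ columns, any $\ell$ cells of the first column can be linked to any $\ell$ cells of the last column. This follows from Menger's theorem: a set of fewer than $\ell$ cells misses the row of some source, the row of some target, and some column. By planarity, the paths preserve the top-to-bottom order.

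We build the required paths from left to right. In stage $s$ we use the columns $c_{s-1}+1,\dots,c_s$. We lead the $k-s+1$ unfinished paths to consecutive cells of column $c_s$, chosen so that the path destined for this column arrives in the middle row. That path stops, and the others take one step to the right.
\end{proof}

\begin{lemma}\label{lem:grid}
Let $V(M)$ be $(q,k^2)$-unbreakable in $G$, and let $(B_p)$ be a model of the $N\times N$ grid in $G$. Let $M_0=\{x_iy_i: i\in[R]\}\subseteq M$, where $x_i\in B_{p_i}$ and the vertices $y_i$ are distinct. Then $\nu(G,M_0)\ge k$.
\end{lemma}

\begin{proof}
Divide the columns into $2k^2$ consecutive blocks of $2kr$ columns each. Every block contains $r$ sites. Let $X_j$ and $Y_j$ be the sets of the vertices $x_i$ and $y_i$, respectively, for which $p_i$ is in block $j$.

Call the first $k$ columns of a block its \emph{lanes}. Consider the cells of block $j$ that lie in the rows $k+1,\dots,3k-1$ and not in a lane. They form a subgrid whose middle row contains the sites of the block. Let $\Gamma_j$ be the union of their branch sets. The sets $\Gamma_j$ are connected and pairwise disjoint, and $X_j\subseteq\Gamma_j$.

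In each of the rows $k+1,\dots,2k$, take the cell in the last lane of block $j$. Choose a vertex of its branch set that is adjacent to the branch set of the next cell to the right. Let $T_j$ be the set of these $k$ vertices.

Suppose first that, for some $j$, the graph $G-\Gamma_j$ contains $k$ disjoint paths from $Y_j\setminus\Gamma_j$ to $T_j$. By Lemma~\ref{lem:wires}, we can continue them inside $\Gamma_j$ so that the path starting in $y_i$ ends in $x_i$. Then we are done.

By Menger's theorem, we may therefore assume that for every $j$ there is a set $Z_j\subseteq V(G)\setminus\Gamma_j$ with $|Z_j|<k$ such that $G-\Gamma_j-Z_j$ has no path from $Y_j$ to $T_j$. Draw an arc from $j$ to $j'$ if $Z_j$ meets $\Gamma_{j'}$. All out-degrees are less than $k$, so the underlying graph is $(2k-1)$-colorable. It thus has an independent set $J$ of size $k$.

We claim that
\begin{equation}\label{eq:blocked}
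\text{for distinct $j,j'\in J$, the graph $G-\Gamma_j-Z_j$ has no path from $Y_j$ to $\Gamma_{j'}$.}
\end{equation}
Since $|Z_j|<k$, the set $Z_j$ avoids the branch sets along one of the top $k$ rows. For each of the blocks $j$ and $j'$, it also avoids the branch sets along one lane, and those along the part within the lanes of one of the rows $k+1,\dots,2k$. The union of all these branch sets is connected, avoids $\Gamma_j$, contains a vertex of $T_j$, and is adjacent to $\Gamma_{j'}$. The set $\Gamma_{j'}$ is connected and avoids $Z_j$. So a path from $Y_j$ to $\Gamma_{j'}$ could be continued to $T_j$, which proves~\eqref{eq:blocked}.

Let $Z=\bigcup_{j\in J}Z_j$, so that $|Z|\le k^2$. The sets $X_j$ and $Y_j$ each consist of $r>q$ terminals. By unbreakability, $G-Z$ contains a path from $Y_j$ to $X_j$ for every $j\in J$. Let $P_j$ be its initial part up to the first vertex in $\Gamma_j$. This may be a single vertex.

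Let $j,j'\in J$ be distinct. By~\eqref{eq:blocked}, $P_j$ avoids $\Gamma_{j'}$, and likewise $P_{j'}$ avoids $\Gamma_j$. If $P_j$ and $P_{j'}$ had a common vertex, we could follow $P_j$ to this vertex and then $P_{j'}$ to $\Gamma_{j'}$, again contradicting~\eqref{eq:blocked}. Hence the $k$ connected sets $V(P_j)\cup\Gamma_j$, for $j\in J$, are pairwise disjoint. Each contains both ends of a demand of $M_0$.
\end{proof}

\subsection{Deleting a vertex from a wall that contains terminals}

\begin{lemma}\label{lem:flat}
Let $V(M)$ be $(q,k^2)$-unbreakable in $G$, let $G'$ be an induced subgraph of $G$, and let $K,t\ge1$. Suppose that we are given outcome~(iii) of Proposition~\ref{prop:flat} for $G'$, with walls of height $h(a(t)+R,K+R)$. Then we can find in fpt time either $k$ disjoint valid paths in $G$, or a vertex $v$ of $G'$ with
\[\nu(G'-v,M)\ge\min\{K,\nu(G',M)\}.\]
\end{lemma}

\begin{proof}
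Let $A$ be the given set and $(B_p)$ the given grid model. Form a bipartite graph between the sites and the vertices of $G'$, in which $p_i$ is adjacent to $y$ if $y$ has a partner in $B_{p_i}$. If it has a matching of size $R$, then Lemma~\ref{lem:grid} applies in $G$, and we find the paths with Proposition~\ref{prop:dp}.

Otherwise, by K\H{o}nig's theorem, it has a vertex cover of size less than $R$. Let $Z$ be the set of vertices of $G'$ in this cover. Each of them lies in at most one branch set. So there is a site $p$ that is not in the cover and satisfies $B_p\cap Z=\emptyset$. In $G'$, all partners of vertices of $B_p$ lie in $Z$.

Let $G^+=G'\oplus Z$, and let $Z^*$ be its set of new vertices. We have $G^+-(A\cup Z^*)=G'-A$, so the wall in $B_p$ is flat in this graph. Let $v\in B_p$ be the vertex that Proposition~\ref{prop:irr} gives for $G^+$, the set $A\cup Z^*$, this wall, and $\ell=K+R$.

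Consider at most $K$ disjoint valid paths in $G'$. If one of them has an end in $B_p$, then its other end is some $z\in Z$, and we extend the path from its end in $B_p$ to $z^*$. We add each vertex of $Z^*$ that is still unused as a one-vertex path. The result is a linkage in $G^+$ with at most $K+R$ paths and no end in $B_p$. So $G^+-v$ has a linkage with the same pattern. Every vertex of $Z^*$ is an end of this linkage, and hence is not an internal vertex of it. Deleting $Z^*$ leaves as many disjoint valid paths as we started with, and they lie in $G'-v$.
\end{proof}

\section{Computing representatives}\label{sec:types}

\subsection{Compositionality of types}

Let $U\subseteq V(G)$, and let $\bar x=(x_1,\dots,x_\ell)$ be a tuple of distinct vertices of $U$. A linkage \emph{fits} $(U,\bar x)$ if its ends in $U$ are exactly $x_1,\dots,x_\ell$. We define $\type_U(\bar x)$ to be the set of patterns of the linkages in $G[U\cup N(U)]$ that fit $(U,\bar x)$, where each $x_i$ is replaced by the symbol $i$. This is a version of the folios of~\cite{RS95}, and it plays the role that annotated types play in~\cite{SSSTV24}.

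For given $U$ and $\ell$, the number of types is bounded by a computable function of $|N(U)|+\ell$. By Proposition~\ref{prop:dp}, types can be computed in fpt time for this parameter.

\begin{lemma}\label{lem:exchange}
\leavevmode
\begin{enumerate}
\item Suppose that $\type_U(\bar x)=\type_U(\bar x')$, and that $G$ has a linkage that fits $(U,\bar x)$. Then $G$ has a linkage whose pattern is obtained from it by substituting $\bar x'$ for $\bar x$.
\item Let $U_1,\dots,U_d$ be disjoint subsets of $U$. If $\type_{U_i}(\bar x_i)=\type_{U_i}(\bar x_i')$ for all $i\in[d]$, then $\type_U(\bar x_1\cdots\bar x_d)=\type_U(\bar x_1'\cdots\bar x_d')$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement is Observation~\ref{obs:replace} for the separation $(V(G)\setminus U,\,U\cup N(U))$. For the second, apply the first statement in the graph $G[U\cup N(U)]$, once for each $U_i$. This is possible because that graph contains $U_i\cup N(U_i)$.
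\end{proof}

\subsection{Graphs of bounded treewidth}

Fix an integer $d\ge2$ with $d\ge3362^{1/\varepsilon}$. It is a constant, on which the exponents of running times may depend. Let
\[\lambda=2(41d)^2=3362\,d^2,\qquad L=\lceil\log_dk\rceil,\qquad K=\lambda^L.\]
Then $K\le\lambda\cdot k^{\log_d\lambda}\le\lambda\cdot k^{2+\varepsilon}$. This value of $K$ is used in the rest of the paper. The goal of this subsection is the following lemma, in which it is essential that $K$ does not depend on $w$.

\begin{lemma}\label{lem:tw}
Given $G$, $M$, $k$, and a tree decomposition of $G$ of width $w$, we can in time $f(k,w)\cdot n^{O(1)}$ either find $k$ disjoint valid paths or conclude that $\nu(G,M)<K$.
\end{lemma}

Let $T$ be a rooted tree in which every node has at most two children. A \emph{region} is a set of nodes that is left by at most four edges of $T$. There are $O(|V(T)|^4)$ regions. The next proof uses closure under least common ancestors, as in~\cite{FLMS12}.

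\begin{lemma}\label{lem:tree}
Let $Q$ be a region, and let $F$ be a set of $m\ge\lambda$ pairwise disjoint pairs of leaves in $Q$. Then $Q$ contains $d$ pairwise disjoint regions, each of which contains at least $m/\lambda$ pairs of $F$.
\end{lemma}

\begin{proof}
Mark the $2m$ leaves that occur in $F$. Repeatedly select a lowest node whose remaining subtree has more than $m/(4d)$ marked leaves, and remove this subtree. We select fewer than $8d$ nodes, and none of them is a leaf, since $m/(4d)\ge1$. Select also the upper end of every edge leaving $Q$. Let $S$ be the closure of the selected nodes under least common ancestors. Then $|S|\le2(8d+4)\le20d$, and $S$ contains no leaf.

Call the components of $T-S$ \emph{pieces}. There are at most $2|S|+1\le41d$ pieces. Each has at most $m/(4d)$ marked leaves, and each is contained in $Q$ or disjoint from $Q$. A piece is left by at most one edge upwards. It is also left by at most one edge downwards, since otherwise it would contain the least common ancestor of two nodes of $S$. So a union of at most two pieces is a region.

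Group the pairs of $F$ according to the set of one or two pieces that contain their leaves. There are at most $(41d)^2=\lambda/2$ groups. Call a group \emph{heavy} if it has at least $m/\lambda$ pairs. More than $m/2$ pairs belong to heavy groups.

Take a maximal collection of heavy groups no two of which share a piece. Suppose that it has fewer than $d$ members. Then its at most $2(d-1)$ pieces contain a leaf of every pair in a heavy group. But they contain at most $2(d-1)\cdot m/(4d)<m/2$ marked leaves, a contradiction. So the collection has at least $d$ members, and their pieces form the required regions.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tw}]
For each demand $xy$, attach a new pendant vertex to $x$ and another one to $y$, and move the demand to these two vertices. This does not change $\nu$, and solutions translate back. Order the two ends of each demand arbitrarily.

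Turn the decomposition into a rooted decomposition $(T,\bag)$ of polynomial size and width at most $\max\{w,1\}$, with the following properties. Every node has at most two children. Every terminal occurs in exactly one bag, which belongs to a leaf, and different terminals occur at different leaves. We identify the terminals with these leaves.

For a region $Q$, let $U(Q)$ be the set of vertices that occur only in bags of nodes of $Q$. A terminal is in $U(Q)$ exactly if its leaf is in $Q$. The map $U$ preserves inclusion and disjointness. Every vertex of $N(U(Q))$ lies in the adhesion of an edge leaving $Q$, so $|N(U(Q))|\le4(w+2)$.

We define \emph{$(Q,i)$-tuples} recursively. A $(Q,0)$-tuple is a demand with both ends in $Q$. For $i\ge1$, a $(Q,i)$-tuple is a concatenation $\bar x_1\cdots\bar x_d$, where $\bar x_s$ is a $(Q_s,i-1)$-tuple and $Q_1,\dots,Q_d$ are disjoint regions contained in $Q$. Thus a $(Q,i)$-tuple lists the ends of $d^i$ distinct demands. By Lemma~\ref{lem:tree} and induction, every set of at least $\lambda^i$ demands within $Q$ contains the demands of some $(Q,i)$-tuple.

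For $i=0,\dots,L$ and every region $Q$, we compute a set $\Rep(Q,i)$ of $(Q,i)$-tuples. For $i=0$, the candidates are all $(Q,0)$-tuples. For $i\ge1$, the candidates are all concatenations of members of $\Rep(Q_1,i-1),\dots,\Rep(Q_d,i-1)$, over all choices of disjoint regions $Q_1,\dots,Q_d\subseteq Q$. We compute the type in $U(Q)$ of every candidate, and we keep one candidate of each type. By Lemma~\ref{lem:exchange}(2) and induction on $i$, every $(Q,i)$-tuple has the same type in $U(Q)$ as some member of $\Rep(Q,i)$.

We have $k\le d^L<dk$. So the size of each set $\Rep(Q,i)$ is bounded by a function of $k$ and $w$, and the computation takes time $f(k,w)\cdot n^{O(d)}$.

Finally, for each member of $\Rep(V(T),L)$, we test whether its demands can be joined by disjoint paths. If so, we return $k$ of these paths. Suppose that $\nu(G,M)\ge K=\lambda^L$. Then the demands of a solution contain those of a $(V(T),L)$-tuple. Its type in $U(V(T))=V(G)$ contains the pattern $\{\{1,2\},\{3,4\},\dots\}$. The same holds for its representative, so one of the tests succeeds.
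\end{proof}

\section{The approximation algorithm}\label{sec:algo}

We first solve the instances in which the terminals are unbreakable. Then we reduce the general case to them.

\subsection{Unbreakable terminal sets}

\begin{lemma}\label{lem:core}
Given $G$, $M$, $k$, and $q\ge1$ such that $V(M)$ is $(q,k^2)$-unbreakable in $G$, we can in time $f(k,q)\cdot n^{O(1)}$ either find $k$ disjoint valid paths or conclude that $\nu(G,M)<K$.
\end{lemma}

\begin{proof}
Compute a maximal set of pairwise disjoint demands. Suppose first that it has fewer than $(3k+1)q$ members, and let $Z_0$ be the set of their ends. Every valid path has an end in $Z_0$. So $\nu(G,M)\ge k$ holds if and only if, for some $Z\subseteq Z_0$ of size $k$, the graph $G\oplus Z$ has a linkage joining $z$ to $z^*$ for all $z\in Z$. We decide this with Proposition~\ref{prop:dp}, and we answer accordingly, using $k\le K$.

Otherwise, fix a set $M_0$ of $(3k+1)q$ disjoint demands. If $\nu(G,M_0)\ge k$, we return the paths. So assume that $\nu(G,M_0)<k$.

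Take the least $t$ allowed in Corollary~\ref{cor:clique}, take $R$ and $N$ as in Section~\ref{sec:flat}, and let $h=h(a(t)+R,K+R)$. All these numbers depend only on $k$ and $q$. We maintain an induced subgraph $G'$ of $G$ with
\[\nu(G',M)\ge\min\{K,\nu(G,M)\},\]
starting with $G'=G$. In each round we apply Proposition~\ref{prop:flat} to $G'$.
\begin{itemize}
\item In outcome~(i), we apply Lemma~\ref{lem:tw} to $G'$ and stop. Its answer is correct for $G$ by the invariant.
\item In outcome~(ii), we delete the vertex given by Corollary~\ref{cor:clique}. The corollary applies because $2k\le k^2$.
\item In outcome~(iii), Lemma~\ref{lem:flat} gives either $k$ disjoint valid paths, which we return, or a vertex, which we delete.
\end{itemize}
The deletions preserve the invariant. Corollary~\ref{cor:clique} and Lemma~\ref{lem:flat} require unbreakability only in $G$, which never changes. There are at most $n+1$ rounds.
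\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We set
\[\theta=k^2,\qquad q=2^\theta+2\theta,\qquad g=k\theta(2K+k).\]
Since $K=O(k^{2+\varepsilon})$, we have $g=O(k^{5+\varepsilon})$. We give an algorithm that returns only valid solutions, and that finds one whenever $\nu(G,M)\ge g$. If it finds none, it reports that $\nu(G,M)<g$.

\subsubsection{The algorithm}

\paragraph{Selecting bags}
Compute the decomposition $(T,\bag)$ of Proposition~\ref{prop:decomp}. We then perform the usual greedy packing along a tree, as in~\cite{RS86}. As long as the remaining graph contains a valid path, choose a deepest node $t$ such that the remaining part of $\cone(t)$ contains a valid path. Record this path, select $\bag(t)$, and remove $\cone(t)$.

The recorded paths are disjoint. If there are $k$ of them, we return them. Otherwise fewer than $k$ bags are selected. For each selected bag $\beta$, we perform the following steps in the original graph $G$.

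\paragraph{Classes}
For $\sigma\subseteq\beta$, let $U_\sigma$ be the union of the components of $G-\beta$ whose neighborhood is exactly $\sigma$. If $U_\sigma\ne\emptyset$, then $N(U_\sigma)=\sigma$. Moreover $\sigma$ is then contained in an adhesion, so $|\sigma|\le\theta$. The \emph{classes} are the non-empty sets $U_\sigma$ and the singletons $\{v\}$ with $v\in\beta$. They partition $V(G)$. A demand is \emph{local} if its two ends lie in the same class.

Form a bipartite graph in which every class $U_\sigma$ containing a local demand is adjacent to the vertices of $\sigma$. For each edge between $U_\sigma$ and $u$, the set $U_\sigma\cup\{u\}$ is connected and contains a valid path. So a matching of size $k$ gives $k$ disjoint valid paths. If there is such a matching, we return these paths.

\paragraph{Representatives}
In each class $U=U_\sigma$, compute $\type_U(x)$ for all $x\in U$, and choose one vertex of each type that occurs. Let $\rep(x)$ be the chosen vertex with the type of $x$. For $x\in\beta$, put $\rep(x)=x$. Each class has at most $\tau$ representatives, where $\tau$ depends only on $k$.

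A \emph{selection} is a set $X$ that consists of one representative from each class. We compute a family $\mathcal X$ of selections such that any $2K$ representatives from distinct classes are contained in some member of $\mathcal X$. This is done by color coding~\cite{AYZ95}. Number the representatives of each class by $1,\dots,\tau$, with repetitions if necessary. Take a perfect family of hash functions from the classes to $[2K]$, and compose each of them with all maps from $[2K]$ to $[\tau]$. This takes fpt time.

For each $X\in\mathcal X$, let
\[M_X=\bigl\{\rep(x)\rep(y)\ :\ xy\in M\text{ is not local and }\rep(x),\rep(y)\in X\bigr\}.\]
Apply Lemma~\ref{lem:core} to $G$, $M_X$, $k$, and $q$. If it returns $k$ paths, choose for each of them a demand of $M$ that gave rise to its pair of ends. Join these $k$ demands with Proposition~\ref{prop:dp}, and return the result.

\subsubsection{Proof of correctness}

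We check that Lemma~\ref{lem:core} is applicable, that its solutions can be translated back, and that a large solution is not missed.

\paragraph{Every selection is $(q,\theta)$-unbreakable}
Let $X$ be a selection, and let $(A,B)$ be a separation of order at most $\theta$. Since $\beta$ is $(\theta,\theta)$-unbreakable, we may assume that $|A\cap\beta|\le\theta$.

Consider a vertex $x\in(A\cap X)\setminus\beta$, and let $C$ be its component in $G-\beta$. Different vertices $x$ lie in different classes, and hence in different components. So $C$ meets $A\cap B$ for at most $\theta$ of them. For each of the others, $C\subseteq A\setminus B$, and therefore $N(C)\subseteq A\cap\beta$. There are at most $2^\theta$ of these, as their components have different neighborhoods. In total, $|A\cap X|\le\theta+\theta+2^\theta=q$.

Since $V(M_X)\subseteq X$, Lemma~\ref{lem:core} is applicable.

\paragraph{Solutions translate back}
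The ends of $k$ disjoint $M_X$-valid paths are $2k$ distinct vertices of $X$, so they lie in distinct classes. For each such end in a class $U_\sigma$, Lemma~\ref{lem:exchange}(1) lets us replace it by the terminal that it represents. We do this one class at a time. Hence the $k$ chosen demands of $M$ can be joined by disjoint paths.

\paragraph{A large solution is not missed}
Suppose that $\nu(G,M)\ge g$ and that fewer than $k$ bags were selected. We first show that every valid path $P$ meets a selected bag. The path $P$ meets some removed cone. Let $\cone(t)$ be the first one, so that $P$ is still intact when $t$ is chosen. If $P$ avoided $\bag(t)$, it would lie in the cone of a child of $t$, contradicting the choice of $t$.

So there are a selected bag $\beta$ and a family $\mathcal P$ of $\theta(2K+k)$ disjoint valid paths that all meet $\beta$. A path of $\mathcal P$ with an end in $U_\sigma$ contains a vertex of $\sigma$. Hence every class contains ends of at most $\theta$ paths of $\mathcal P$.

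Suppose that at least $k\theta$ paths of $\mathcal P$ join local demands. Then $k$ of them have their ends in distinct classes $U_\sigma$. Each of these paths contains a vertex of its set $\sigma$, and these vertices are distinct. So the bipartite graph has a matching of size $k$, and the algorithm succeeds.

Otherwise, at least $2\theta K$ paths of $\mathcal P$ join demands that are not local. Repeatedly choose one of these paths, and discard the at most $2\theta$ paths that have an end in one of its two classes. We obtain $K$ paths whose $2K$ ends lie in distinct classes. By Lemma~\ref{lem:exchange}(1), we can replace these ends by their representatives. Some $X\in\mathcal X$ contains all these representatives. Then $\nu(G,M_X)\ge K$, so Lemma~\ref{lem:core} returns $k$ paths, and the algorithm succeeds.

\subsubsection{Running time}

We process fewer than $k$ bags. For each of them we compute at most $n$ types, each with $|N(U)|+\ell\le\theta+1$, and we call Lemma~\ref{lem:core} $|\mathcal X|$ times. The numbers $\theta$, $q$, $\tau$, and $K$ are computable functions of $k$. The exponent of $n$ depends only on $d$, that is, only on $\varepsilon$. This proves Theorem~\ref{thm:main}.\qed

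\subsection{Proof of Corollary~\ref{cor:main}}

For the first statement, run the algorithm for $k=1,2,\dots$ until it fails for the first time. This happens for some $k\le\nu+1$. At that point we have $k-1$ paths, and we know that $\nu<c\cdot k^{5+\varepsilon}$.

For the second statement, run the algorithm for all $k\le n$, abort each run after $n^{c+1}$ steps, and return the best solution found. Since $\nu\le n$, the run for $k$ succeeds whenever $f(k)\le\nu$ and $c\cdot k^{5+\varepsilon}\le\nu$. The largest such $k$ tends to infinity with $\nu$.

For edge-disjoint paths, attach two new pendant edges for each demand, one at each of its ends. Pass to the line graph, and let these two edges form the demand. A set of demands can be joined by edge-disjoint paths in the original graph exactly if it can be joined by vertex-disjoint paths in the line graph.\qed

\section{Conclusion}\label{sec:conclusion}

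We have shown that \textsc{Maximum Disjoint Paths} has an fpt approximation for arbitrary demands. Together with the results of Marx and Wollan~\cite{MW15}, this means that, unless $\mathrm{FPT}=\mathrm{W}[1]$, the demand pattern determines whether the problem can be solved exactly in fpt time, while an fpt approximation exists for every pattern.

The main question that remains is the best possible loss. Can $O(k^{5+\varepsilon})$ be replaced by $O(k)$? Our proof loses a factor of $O(k^3)$ when making the terminals unbreakable. The rest of the loss comes from Lemma~\ref{lem:tw}, and the treewidth reduction costs nothing. So a natural first step is to decide whether a constant ratio, independent of the width, can be achieved in time $f(k,w)\cdot n^{O(1)}$ on graphs of treewidth $w$.

It would also be interesting to know whether graph minor theory can be avoided. In particular, can $\nu^{\Omega(1)}$ disjoint valid paths be found in polynomial time?

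\end{document}
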